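\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{quoted}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Grass}{Grass}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\title[Monodromy filtration of GIT complete intersections]{The monodromy filtration of a $p$-adic GIT complete intersection is pure and independent of $l$}
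\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Weight monodromy filtration over a $p$-adic field}

This section sets up the monodromy filtration, records what is known about it, and proves an approximation lemma. Our aim is Theorem 3.3, which carries Terasoma's theorem [Te] to mixed characteristic in two cases. The first is the whole cohomology of a smooth projective variety dominated by a complete intersection in a GIT quotient of a vector space. This includes complete intersections in Grassmannians, and zero loci of globally generated irreducible homogeneous bundles on them. The second is the new cohomology of a cover of an arbitrary smooth projective variety, totally ramified along an ample divisor. Nothing is assumed about $p$, the dimension, or the reduction. We do not settle the case of a general variety.

Let $K$ be a finite extension of $\Q_p$, with integer ring $O_K$, uniformizer $\varpi$ and residue field $\mathbf F_q$. Let $W_K\subset G_K=\Gal(\bar K/K)$ be the Weil group, and let $\deg:W_K\to\Z$ send a geometric Frobenius lift $\Phi$ to $1$. The letter $l$ always denotes a prime different from $p$. Varieties are reduced but may be reducible. We write $H^i(X)$ and $H^i_c(X)$ for the $\Q_l$-cohomology of $X_{\bar K}$.

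Let $H$ be a finite dimensional continuous $\Q_l$-representation of $G_K$. Grothendieck's monodromy theorem gives a nilpotent operator $N:H\to H(-1)$. The monodromy filtration $W_\bullet$ of [D3, 1.6.1] is characterized by
\[
N(W_k)\subset W_{k-2}(-1),\qquad N^k:\Gr^W_kH\xrightarrow{\ \sim\ }\Gr^W_{-k}H(-k)\quad(k\ge0).
\]
For $k\ge 0$, the primitive part $P_kH$ is defined by the exact sequence
\begin{equation}\label{prim}
0\to P_kH\to \Gr_k^WH\xrightarrow{N^{k+1}}\Gr^W_{-k-2}H(-k-1)\to0 .
\end{equation}
Inertia acts on $\Gr^W_kH$ through a finite group. An algebraic number has \emph{weight} $a$ if all its complex conjugates have absolute value $q^{a/2}$. We call $H$ \emph{pure of weight} $w$ if, for every $k$, the eigenvalues of $\Phi$ on $\Gr^W_kH$ have weight $w+k$. For $X$ smooth and projective over a local field, one expects the following.
\begin{enumerate}
\item[(a)] $H^i(X)$ is pure of weight $i$. This is Deligne's weight monodromy conjecture.
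\item[(b)] For $\sigma\in W_K$, the trace of $\sigma$ on $P_kH^i(X)$ is a rational number independent of $l$.
\end{enumerate}

Over a local field of characteristic $p$, Terasoma [Te] deduced (a) from [D3]. He proved independence of $l$ for the action of inertia on $P_k$ and, after a finite extension, for that of Frobenius. The equal characteristic case was completed and extended by T.~Ito [I1], Chiarellotto--Lazda [CL] and Lu--Zheng [LZ].

In mixed characteristic, (a) and (b) are known for good reduction, for abelian varieties, and in dimension at most two ([RZ], [J], [O], [Sa]). Statement (a) is also known for varieties uniformized by Drinfeld's space [I2], and for set-theoretic complete intersections in toric varieties [Sc] and in abelian varieties [W]. When the hypersurfaces in the last two cases are ample, (b) follows from weak Lefschetz and [O]. More recently, K.~Ito and Zou [IZ] proved (a), with results on independence of $l$, for hyper-K\"ahler varieties, and Nakkajima [N] treated semistable varieties whose log special fiber lifts to characteristic zero. The closest work to ours is that of Scholze and T.~Saito, and we use both of their theorems.

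\begin{quoted}[Scholze {[Sc, Theorem 9.6]}]
Statement \textup{(a)} holds for a geometrically connected smooth proper variety over $K$ which is a set-theoretic complete intersection in a smooth projective toric variety.
\end{quoted}

\begin{quoted}[Saito {[Sa, Theorem 0.1]}]
Let $X$ be smooth and proper of dimension $n$ over $K$. Let $\gamma\in CH^n(X\times X)_\Q$, and let $\sigma\in W_K$ have $\deg\sigma\ge0$. Then $\sum_i(-1)^i\Tr(\sigma\gamma\mid H^i(X))$ is a rational number independent of $l$.
\end{quoted}

Purity does not change under a finite extension of $K$. It therefore makes sense for the cohomology of a variety over $\bar K$. For such varieties, the words ``Galois submodule'' and ``equivariant'' refer to a sufficiently small open subgroup of $G_K$.

\begin{definition}
A representation is \emph{subpure of weight} $w$ if, after a finite extension of $K$, it embeds in a representation which is pure of weight $w$.
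\end{definition}

\begin{lemma}\label{sub}
If $H$ is subpure of weight $w$, the eigenvalues of $\Phi$ on $\Gr^W_kH$ have integral weights $\le w+k$. If moreover $H^\vee$ is subpure of weight $-w$, then $H$ is pure of weight $w$.
\end{lemma}

\begin{proof}
We may assume $H\subset H'$ with $H'$ pure of weight $w$. Grouping the generalized eigenspaces of $\Phi$ by weight gives gradings $H=\bigoplus H_a$ and $H'=\bigoplus H'_a$, for which $N$ has degree $-2$. By purity, $N^k$ is injective on $H'_{w+k}$ for $k\geq 0$, hence on $H_{w+k}$.

Choose a homogeneous Jordan basis of $H$. Let $v,Nv,\dots,N^jv$ be one of its strings, with $N^{j+1}v=0$ and $v\in H_{c+j}$. If $c>w$, then $k=c+j-w\ge j+1$ and $N^kv=0$, a contradiction. So $c\le w$. The vector $N^sv$ has weight $c+j-2s$ and contributes to $\Gr^W_{j-2s}$. This proves the first assertion. The second follows from $\Gr^W_k(H^\vee)=(\Gr^W_{-k}H)^\vee$.
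\end{proof}

The next lemma is standard.

\begin{lemma}\label{trace}
For each $l$, let $H_l$ be pure of weight $w$. Assume that $\Tr(\sigma\mid H_l)$ is rational and independent of $l$ whenever $\deg\sigma>0$. Then $\Tr(\sigma\mid P_kH_l)$ is rational and independent of $l$ for all $k\ge0$ and all $\sigma\in W_K$.
\end{lemma}

\begin{proof}
Let $\deg\sigma>0$. Applying the assumption to the powers of $\sigma$, we see that its characteristic polynomial on $H_l$ lies in $\Q[T]$ and is independent of $l$. On $\Gr^W_kH_l$ some power $\sigma^j$ acts as $\Phi^{j\deg\sigma}$. So the characteristic polynomial of $\sigma$ on $\Gr^W_kH_l$ is the product of the $\Q$-irreducible factors whose roots have weight $(w+k)\deg\sigma$. It is thus rational and independent of $l$.

Now let $\sigma$ be arbitrary, and let $R(T)$ be the characteristic polynomial of $\Phi$ on $\Gr^W_kH_l$. Since $R(0)\ne0$, there is a polynomial $\sum_{j>|\deg\sigma|}c_jT^j\in\Q[T]$ congruent to $1$ modulo $R$. Then $\Tr(\sigma)=\sum c_j\Tr(\sigma\Phi^j)$ on $\Gr^W_kH_l$. We conclude by \eqref{prim}.
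\end{proof}

The following lemma compares a degenerate fiber with a $p$-adically close smooth one. It is in the spirit of [Te, Lemma 1.1] and of Kisin's local constancy theorem [K].

\begin{lemma}\label{approx}
Let $S$ be a smooth curve over $K$, let $0\in S(K)$, and let $j:S^\circ=S-\{0\}\to S$ be the inclusion. Let $\cF$ be a lisse $\Q_l$-sheaf on $S^\circ$. After a finite extension of $K$, there are a point $s\in S^\circ(K)$ and an equivariant injection $(j_*\cF)_{\bar0}\to\cF_{\bar s}$.
\end{lemma}

\begin{proof}
We may shrink $S$ and extend $K$. We may also replace $S$ by its normalization in a finite \'etale cover of $S^\circ$, and $0$ by a point above it, because this only enlarges $(j_*\cF)_{\bar 0}$. By trivializing a lattice modulo $l$, we arrange that the arithmetic monodromy group of $\cF$ is pro-$l$. We also arrange that $S$ is affine and that a function $z$ generates the ideal of $0$.

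By the implicit function theorem, the expansions in $K[[z]]$ of a finite set of generators of $\mathcal O(S)$ converge near $0$. Put $z=\varpi^ax$ with $a$ large, and $R=O_K[[x]]$. The expansions then lie in $R[1/\varpi]$, and we obtain a morphism $\Spec R[1/\varpi x]\to S^\circ$.

The ring $R$ is regular and $\varpi x=0$ is a normal crossing divisor. By Abhyankar's lemma [SGA1, XIII 5.3], the pullback of $\cF$ becomes constant once we adjoin $K_\infty=K^{ur}(\varpi^{1/l^\infty})$ and $x^{1/l^\infty}$. So it is given by a representation $F$ of the Galois group $\Pi$ of this cover, and there is an exact sequence
\[
1\to\Z_l(1)\to\Pi\to\Gal(K_\infty/K)\to1 .
\]
The absolute Galois group of $K((x))$ maps to $\Pi$. Its subgroup fixing $\bar K$ maps onto $\Z_l(1)$, and the induced map $G_K\to\Gal(K_\infty/K)$ is the natural one. Hence $(j_*\cF)_{\bar0}=F^{\Z_l(1)}$ as $G_K$-modules.

Let $s$ be the point $x=\varpi$. It gives a homomorphism $G_K\to\Pi$ lifting the natural map to $\Gal(K_\infty/K)$, and $\cF_{\bar s}$ is $F$ with this action. The inclusion $F^{\Z_l(1)}\subset F$ is the required injection.
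\end{proof}

\section{Purity and K\"unneth cycles in the geometric situation}

Throughout this section, varieties are over $\bar K$ and cycles have rational coefficients. We fix an isomorphism $\bar K\simeq\mathbf C$ and use the comparison with singular cohomology. Tate twists are omitted where the Galois action plays no role.

An $m$-cycle $\zeta$ on a variety $U$ defines a linear form $\int_\zeta$ on $H^{2m}_c(U)$, which we extend by zero to the other degrees. It depends only on the rational equivalence class of $\zeta$. It is compatible with proper push-forward and with restriction to open subsets [F, 19.1]. Put $\langle a,b\rangle_\zeta=\int_\zeta a\cup b$.

\begin{definition}
A variety $U$ of pure dimension $m$ is \emph{admissible} if there is an $m$-cycle $\zeta$, with positive coefficient on every irreducible component, which has the following properties.
\begin{enumerate}
\item[(P)] For all $l$ and $i$, every Galois submodule of $H^i_c(U)$ which meets the kernel of $\langle\ ,\ \rangle_\zeta$ trivially is subpure of weight $i$.
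\item[(C)] For every $i$ there is an $m$-cycle $\gamma_i$ on $U\times U$ such that
\[
\int_{\gamma_i}a\times b=\langle a^{(i)},b\rangle_\zeta\qquad\text{for all }a,b\in H^*_c(U(\mathbf C),\Q),
\]
where $a^{(i)}$ is the component of $a$ of degree $i$.
\end{enumerate}
\end{definition}

We begin with general toric complete intersections, with no ampleness assumption. A section of a line bundle on a toric variety is called a \emph{monomial} if it is an eigenvector of the torus. The proof of (2) below combines Voisin's use of the fiber square of a universal family [V] with a property of linear varieties [To].

\begin{lemma}\label{general}
Let $M$ be a smooth projective toric variety of dimension $m+c$. For $1\le\nu\le c$, let $A_\nu\subset H^0(M,L_\nu)$ be a base point free space of sections of a line bundle, spanned by monomials. Let $A$ be a vector space with a linear surjection onto $\bigoplus A_\nu$, and let $\cZ\subset M\times A$ be the universal zero scheme. Assume that $\cZ$ dominates $A$, and let $A^\circ\subset A$ be a dense open set over which $\cZ$ is smooth.
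\begin{enumerate}
\item For $f\in A^\circ(\bar K)$, the group $H^i(\cZ_f)$ is pure of weight $i$.
\item For each $i$ there is a cycle of codimension $m$ on $(\cZ\times_A\cZ)|_{A^\circ}$ whose class restricts, on every fiber, to the $i$-th K\"unneth component of the diagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\cZ$ is a vector bundle over $M$, so $A^\circ$ exists by generic smoothness.

(1) The variety $\cZ_f$ may be disconnected, so we pass to a hypersurface by the Cayley trick. Replacing $M$ by $M\times\PP^2$ and adding two linear equations, we may assume $c\ge2$. Let $\PP$ be the bundle of rank one quotients of $E=\bigoplus L_\nu$. It is a smooth projective toric variety. The section $f$ of $E$ defines a hypersurface $D\subset\PP$, given locally by $\sum y_\nu f_\nu(x)=0$. It is smooth because $f$ is transversal to the zero section. It is connected because the fibers of $D\to M$ are nonempty projective spaces. So Scholze's theorem applies to $D$.

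Let $\iota:\PP|_{\cZ_f}\to D$ be the inclusion and $\pi:\PP|_{\cZ_f}\to \cZ_f$ the projection. The normal bundle of $\iota$ is the kernel of $E\to\mathcal O(1)$. Its top Chern class has degree $(-1)^{c-1}$ on the fibers of $\pi$, so $\pi_*\iota^*\iota_*\pi^*=(-1)^{c-1}$. Hence $H^i(\cZ_f)(1-c)$ is a direct summand of $H^{i+2c-2}(D)$, and (1) follows.

(2) The rational Borel--Moore homology $H_j(R)$ of a complex variety $R$ has Hodge weights $\ge-j$. Say that $R$ has property $(*)$ if, for all $k$, the weight $-2k$ part $\Omega_k(R)$ of $H_{2k}(R)$ is spanned by cycle classes. For $R'\subset R$ closed, the weight bound on $H_{2k-1}(R')$ gives an exact sequence
\[
\Omega_k(R')\to \Omega_k(R)\to \Omega_k(R-R')\to0,
\]
compatible with the corresponding sequence of Chow groups. Thus $(*)$ passes to open subsets, and it holds for $R$ if it holds for $R'$ and $R-R'$. It also passes from a variety to a vector bundle over it. In particular, tori have $(*)$.

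Let $\phi_\nu$ be the map from $M$ to a projective space defined by $A_\nu$. It is equivariant for the torus $\mathbf T$ of $M$. For $I\subset\{1,\dots,c\}$, put $\phi_I=(\phi_\nu)_{\nu\in I}$ and
\[
R_I=\{(x,y)\in M\times M\mid \phi_I(x)=\phi_I(y)\}.
\]
If $(x,y)\in R_I$, then $R_I\cap(\mathbf Tx\times\mathbf Ty)$ is the orbit of $(x,y)$ under the diagonalizable group of pairs $(t,t')$ such that $t^{-1}t'$ fixes $\phi_I(x)$. Such an orbit is a disjoint union of finitely many tori. So $R_I$ has $(*)$, and so does its open subset $R_I^\circ=R_I-\bigcup_{I'\supsetneq I}R_{I'}$.

The sets $R_I^\circ$ stratify $M\times M$. Over $R_I^\circ$, the variety $\cZ\times_A\cZ$ is a vector bundle of rank $\dim A-2c+|I|$. Therefore $\cZ\times_A\cZ$ has $(*)$, and so does the smooth open subset $R=(\cZ\times_A\cZ)|_{A^\circ}$.

The K\"unneth components of the diagonal are invariant under monodromy over $A^\circ$. By the global invariant cycle theorem [D1, 4.1.1], they come from a smooth compactification of $R$, hence from the weight $2m$ part of $H^{2m}(R,\Q)$. Poincar\'e duality identifies this part with $\Omega_{\dim R-m}(R)$, which is spanned by cycles.
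\end{proof}

In the next proposition the zero set may have excess dimension away from $U$. This freedom is needed in the passage to nonabelian quotients.

\begin{proposition}\label{toric}
Let $M$ be a smooth projective toric variety of dimension $m+c$. Let $Y\subset M$ be the common zero set of sections $f_\nu$ of arbitrary line bundles $L_\nu$, $1\le\nu\le c$. Then every open subset $U\subset Y$ of pure dimension $m$ is admissible.
\end{proposition}

\begin{proof}
Multiplying $M$ by $\PP^1$ and adding a linear equation, we may assume $c\ge1$. Fix an irreducible component $U_1$ of $U$. We first construct a family of varieties as in Lemma \ref{general} whose limit dominates $U_1$.

Put $A=\bigoplus H^0(M,L_\nu)$ and $f=(f_\nu)\in A$. Let $\cZ\subset M\times A$ be the universal zero set, and let $\cZ_1$ be an irreducible component of $\cZ$ containing $U_1\times\{f\}$. Then $\dim\cZ_1\ge\dim A+m$. The closure of $U_1$ is an $m$-dimensional component of the fiber of $\cZ_1$ over $f$. By the theorem on fiber dimensions, $\cZ_1$ dominates $A$ and has dimension exactly $\dim A+m$.

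Let $O\subset M$ be the torus orbit containing the image of the generic point of $\cZ_1$. The base locus of $L_\nu$ is stable under the torus, so it either contains $O$ or misses it. Let $J$ be the set of $\nu$ for which it misses $O$. Then $\cZ|_O$ is a vector bundle of rank $\dim A-|J|$ over $O$. Its closure is therefore $\cZ_1$, and $\dim O=m+|J|$.

Choose a toric birational morphism $M'\to\bar O$, with $M'$ smooth and projective, on which the base ideals of the $H^0(M,L_\nu)$, $\nu\in J$, become invertible. After removing the fixed divisors, these spaces give base point free spaces of sections on $M'$ spanned by monomials. Let $\cZ'\subset M'\times A$ be their universal zero scheme. It is irreducible, is proper over $A$, and contains $\cZ|_O$ as a dense open set. So it maps onto $\cZ_1$, and Lemma \ref{general} applies to it.

Take a line in $A$ through $f$ which meets $A^\circ$, and write $0$ for its point $f$. Let $S$ be a neighborhood of $0$ in the line such that $S^\circ=S-\{0\}\subset A^\circ$. Let $\cY$ be the closure of $\cZ'|_{S^\circ}$ in $M'\times S$. Then $h:\cY\to S$ is flat and projective of relative dimension $m$, and $M'\to M$ induces a map $\phi:(\cY_0)_{\rm red}\to Y$.

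We claim that the image of $\phi$ contains $U_1$. The line is defined by $\dim A-1$ equations, so every component of $\cZ_1\times_AS$ has dimension at least $m+1$. A component containing $U_1\times\{0\}$ thus cannot lie in $Y\times\{0\}$, and it dominates $S$. Its part over $S^\circ$ lies in the image of $\cY$ in $M\times S$. This image is closed, which proves the claim. Consequently
\[
\zeta_1=(\phi_*[\cY_0])|_U
\]
is an effective $m$-cycle in which $U_1$ occurs.

Let $\Delta\subset S(\mathbf C)$ be a small disc around $0$, so that $H^*(\cY_\Delta)\simeq H^*(\cY_0)$. For $t\in\Delta$, write $a\mapsto a_t$ for the multiplicative map
\[
H^*_c(U)\to H^*(Y)\to H^*(\cY_0)\simeq H^*(\cY_\Delta)\to H^*(\cY_t).
\]
The cycles $[\cY_0]$ and $[\cY_t]$ are homologous in $\cY_\Delta$, since each is the cap product of the fundamental class with the pullback of the generator of $H^2_c(\Delta,\Z)$ (see [F, 19.2]). Hence
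\begin{equation}\label{pair}
\int_{\cY_t}a_t\cup b_t=\langle a,b\rangle_{\zeta_1}.
\end{equation}
Let $\cF$ be the lisse sheaf $R^ih_*\Q_l|_{S^\circ}$. Proper base change and Lemma \ref{approx} give equivariant maps
\begin{equation}\label{spec}
H^i_c(U)\to H^i(\cY_0)\to(j_*\cF)_0\hookrightarrow H^i(\cY_s)
\end{equation}
for some $s\in S^\circ(\bar K)$. The last group is pure of weight $i$ by Lemma \ref{general}(1). If $a$ maps to zero in $(j_*\cF)_0$, then $a_t=0$ for $t\ne0$. So by \eqref{pair}, the kernel of \eqref{spec} lies in the kernel of $\langle\ ,\ \rangle_{\zeta_1}$.

Next, pull back the appropriate cycle class of Lemma \ref{general}(2) to $(\cY\times_S\cY)|_{S^\circ}$. Represent it by a cycle, discard the components contained in fibers, and take the closure $\Gamma$ in $\cY\times_S\cY$. For small $t\ne0$ we have
\[
\int_{\Gamma_t}a_t\times b_t=\int_{\cY_t}a^{(i)}_t\cup b_t=\langle a^{(i)},b\rangle_{\zeta_1}.
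\]
As above, $\Gamma_0$ and $\Gamma_t$ are homologous in $\cY_\Delta\times\cY_\Delta$. So the restriction of $(\phi\times\phi)_*\Gamma_0$ to $U\times U$ satisfies the identity in (C) for $\zeta_1$.

Finally, let $U_1$ run through the components of $U$, and let $\zeta$ be the sum of the cycles $\zeta_1$. The sum of the cycles just found proves (C). The direct sum of the maps \eqref{spec} has a target pure of weight $i$, and its kernel lies in the kernel of $\langle\ ,\ \rangle_\zeta$. This proves (P).
\end{proof}

We turn to nonabelian quotients. Let $G$ be a connected reductive group, $V$ a representation of $G$, and $\theta$ a character of $G$. Let $V^\theta$ be the set of $\theta$-stable points with trivial stabilizer. Thus $x\in V^\theta$ if its stabilizer is trivial and there is a polynomial $\varphi$, semi-invariant for a positive power of $\theta$, such that $Gx$ is a closed subset of $\{\varphi\ne0\}$. The set $V^\theta$ is open, and it is a $G$-torsor over a smooth quasi-projective variety $V^\theta/G$.

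\begin{definition}
Let $f:V\to V'$ be an equivariant polynomial map to another representation of $G$. It defines a section of a vector bundle of rank $\dim V'$ on $V^\theta/G$. A \emph{GIT complete intersection} is an open subset of the zero set of such a section which has pure codimension $\dim V'$ in $V^\theta/G$.
\end{definition}

The condition is set-theoretic, and the variety may be singular or reducible.

\begin{example}\label{ex}
(1) Take $G$ to be a torus. By Cox's quotient construction, every set-theoretic complete intersection in a smooth projective toric variety is a GIT complete intersection.

(2) Let $0<m<r$. Let $G=GL_m\times GL_{r-m}$ act on
\[
V=\Hom(\bar K^m,\bar K^r)\oplus\Hom(\bar K^r,\bar K^{r-m})
\]
by $(g,h)(\alpha,\beta)=(\alpha g^{-1},h\beta)$, and put $\theta(g,h)=\det(g)^{-1}\det(h)$. Then $V^\theta$ consists of the pairs with $\alpha$ injective and $\beta$ surjective, and $V^\theta/G=\Grass(m,r)^2$. The equation $\beta\alpha=0$ cuts out the diagonal, with the expected codimension.

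Let $\mathcal S$ and $\mathcal Q$ be the tautological subbundle and quotient bundle on $\Grass(m,r)$. The globally generated irreducible homogeneous bundles are the products of Schur powers $\mathbb S_\lambda\mathcal S^\vee\otimes\mathbb S_\mu\mathcal Q$. By Borel--Weil, the sections of such a bundle form an irreducible $GL_r$-module. So they all extend from the diagonal to sections of $\mathbb S_\lambda\mathcal S^\vee\boxtimes\mathbb S_\mu\mathcal Q$. These are equivariant polynomial maps on $V$, because $V-V^\theta$ has codimension at least $2$.

The same argument applies to a product of Grassmannians and a direct sum of external products of these bundles. \emph{Every zero set of the expected codimension of a section of such a sum is a GIT complete intersection.} This includes the flag varieties of $GL_r$, the orthogonal and symplectic Grassmannians, and all complete intersections cut out in them by polynomials in the Pl\"ucker coordinates. It also includes the varieties of linear subspaces on a complete intersection in $\PP^{r-1}$, when they have the expected dimension.
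\end{example}

The comparison of $G$-quotients with quotients by a maximal torus goes back to Ellingsrud--Str\o mme [ES] and Martin [M]. We use it here with compact supports.

\begin{proposition}\label{git}
Every GIT complete intersection is admissible.
\end{proposition}

\begin{proof}
Let $U\subset V^\theta/G$ be as in the definition, of dimension $m$, and let $\tilde U$ be its inverse image in $V^\theta$. Choose a maximal torus and a Borel subgroup $T\subset B\subset G$, and put $u=\dim G/B$. Consider
\[
U'=\tilde U/T\xrightarrow{\ \rho\ }F=\tilde U/B\xrightarrow{\ \tau\ }U,\qquad\pi=\tau\rho .
\]
The map $\tau$ is a $G/B$-bundle. The map $\rho$ is a Zariski locally trivial bundle with fiber $B/T\simeq\A^u$.

We first check that $U'$ is admissible. Let $V_T^\theta$ be defined like $V^\theta$, with $T$ in place of $G$. If $x\in V^\theta$, then $Tx$ is closed in $Gx\simeq G$, so $V^\theta\subset V^\theta_T$. Choose a basis of weight vectors of $V$. The diagonal torus of $GL(V)$ commutes with $T$, so it preserves $V^\theta_T$. Thus $V^\theta_T/T$ is a smooth quasi-projective toric variety. By equivariant compactification and toric resolution, it is open in a smooth projective toric variety $M$.

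As a representation of $T$, the space $V'$ is a sum of $c=\dim V'$ characters. So $f$ becomes a collection of $c$ sections of line bundles on $V^\theta_T/T$. These extend to sections of line bundles on $M$, after twisting by boundary divisors. The variety $U'$ is open in their zero set and has pure dimension $m+2u=\dim M-c$. By Proposition \ref{toric} it is admissible, with some cycle $\zeta'$. As $\pi$ is smooth with irreducible fibers, $\zeta'=\pi^*\zeta$ for a cycle $\zeta$ with positive coefficient on every component of $U$.

The trace map $\rho_!:H^{i+2u}_c(U')(u)\to H^i_c(F)$ is an isomorphism. So we have an equivariant map
\[
\lambda=\rho_!^{-1}\tau^*:H^i_c(U)\to H^{i+2u}_c(U')(u).
\]
We claim that there is an integer $\chi\ne0$ with
\begin{equation}\label{iso}
\langle\lambda a,\lambda b\rangle_{\zeta'}=\chi\,\langle a,b\rangle_\zeta .
\end{equation}
It suffices to prove this in singular cohomology. There $\lambda$ is induced by the map of complexes $\epsilon:\Q\to R\tau_*\Q\simeq R\pi_!\Q[2u]$ on $U$. Consider the composite
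\[
\Q=\Q\otimes\Q\xrightarrow{\epsilon\otimes\epsilon}R\pi_!\Q[2u]\otimes R\pi_!\Q[2u]\xrightarrow{\ \cup\ }R\pi_!\Q[4u]\xrightarrow{\rm trace}\Q .
\]
It is an endomorphism of a constant sheaf, so it can be computed on stalks. On each stalk it is the self-intersection number $\chi$ of the class in $H^{2u}_c(G/T)$ whose integral along the fibers of $G/T\to G/B$ is $1$. Thus $\pi_!(\lambda a\cup\lambda b)=\chi\,a\cup b$, which gives \eqref{iso}.

To compute $\chi$, choose a maximal compact subgroup $G_c$ in which $T_c=G_c\cap T$ is a maximal torus. The compact submanifold $G_c/T_c\subset G/T$ is a section of $G/T\to G/B$, so our class is its Poincar\'e dual up to sign. Its tangent spaces are real forms of those of $G/T$. Its normal bundle is therefore isomorphic to its tangent bundle. Hence $\pm\chi$ is the Euler characteristic of $G/B$, that is, the order of the Weyl group. This proves the claim.

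Let $E\subset H^i_c(U)$ be as in (P). By \eqref{iso}, $\lambda$ embeds $E(-u)$ in $H^{i+2u}_c(U')$, and the image meets the kernel of $\langle\ ,\ \rangle_{\zeta'}$ trivially. So $E(-u)$ is subpure of weight $i+2u$. This proves (P) for $U$.

Let $\gamma'$ be the cycle on $U'\times U'$ given by (C) in degree $i+2u$. Since $\rho\times\rho$ is an affine space bundle, $\gamma'$ is rationally equivalent to $(\rho\times\rho)^*\delta$ for an $m$-cycle $\delta$ on $F\times F$ [F, Proposition 1.9]. Then
\[
\int_\delta\tau^*a\times\tau^*b=\int_{\gamma'}\lambda a\times\lambda b=\chi\,\langle a^{(i)},b\rangle_\zeta .
\]
So $\gamma_i=\chi^{-1}(\tau\times\tau)_*\delta$ proves (C) for $U$.
\end{proof}

Because open subsets are allowed, the class contains all smooth affine varieties.

\begin{lemma}\label{affine}
A smooth affine variety $U$ of pure dimension $m\geq 1$ is a GIT complete intersection.
\end{lemma}

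\begin{proof}
Embed $U$ in $\A^r$, $r>m$, with ideal $I$. Since $U$ is affine, there is an idempotent $r\times r$ matrix over $\mathcal O(U)$ whose kernel is the tangent bundle. Its rows are sections of the conormal bundle $I/I^2$. Lift them to $v_1,\dots,v_r\in I$. The resulting map $v:\A^r\to\A^r$ vanishes on $U$, and for $x\in U$ its Jacobian matrix $Dv(x)$ is idempotent with kernel $T_xU$.

Add the trivial representation $\A^r$ to the space $V$ of Example \ref{ex}(2), and put
\[
f(x,\alpha,\beta)=\bigl(\beta\alpha,\ \beta\,Dv(x)\,\alpha,\ \beta\,v(x)\bigr).
\]
These are $2m(r-m)+(r-m)$ equations on $\A^r\times\Grass(m,r)^2$, so the expected dimension is $m$. Their zero scheme is
\[
Y=\{(x,\Lambda)\in\A^r\times\Grass(m,r)\mid Dv(x)\Lambda\subset\Lambda,\ v(x)\in\Lambda\}.
\]
It contains $U$, embedded as a closed subscheme by $x\mapsto(x,T_xU)$.

Let $(\xi,\eta)\in\bar K^r\oplus\Hom(\Lambda,\bar K^r/\Lambda)$ be a tangent vector to $Y$ at such a point. There $v(x)=0$, and $Dv(x)$ is zero on $\Lambda$ and the identity on $\bar K^r/\Lambda$. So the two conditions linearize to
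\[
\eta+(\partial_\xi Dv)|_\Lambda=0\ \text{ in }\Hom(\Lambda,\bar K^r/\Lambda),\qquad \xi\in\Lambda .
\]
The tangent space of $Y$ thus has dimension $m$ at each point of $U$. Hence $Y$ coincides with $U$ near $U$, that is, $U$ is open in $Y$.
\end{proof}

\section{Proof of the main theorem}

We first prove a weight bound for all smooth affine varieties. It may be compared with the purity of nearby cycles, which Hansen and Zavyalov [HZ] prove by tilting when the generic fiber has \'etale coordinates locally on the formal model.

\begin{proposition}\label{half}
Let $U$ be a smooth affine variety of pure dimension $n$ over $K$. Then $H^n_c(U)$ is subpure of weight $n$. In particular, the eigenvalues of Frobenius on $\Gr^W_kH^n_c(U)$ have weights $\le n+k$.
\end{proposition}

\begin{proof}
The case $n=0$ is clear, so let $n\ge1$. We extend $K$ as needed. Take a closed embedding $U\subset\A^r$. Choose a smooth projective compactification $\bar U$, with simple normal crossing boundary $D=\sum D_\nu$, on which the embedding extends to a morphism to $\PP^r$. The hyperplane at infinity pulls back to $\sum a_\nu D_\nu$ with all $a_\nu>0$. Let $d$ be a prime larger than all $a_\nu$.

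By Bertini's theorem there is an affine linear function $g$ with the following property. For all $t$ outside a finite set $\Sigma\ni0$, the hyperplane $1+tg=0$ pulls back to a smooth divisor $E_t$ transversal to all strata of $D$. Consider the smooth affine morphism
\[
h:\mathcal U=\{(x,y,t)\in U\times\mathbf G_m\times\A^1\mid y^d=1+tg(x)\}\to\A^1 .
\]
Let $\cF$ be the direct summand of $R^nh_!\Q_l$ complementary to the $\mu_d$-invariants. Then $\cF_0\simeq H^n_c(U)^{\oplus(d-1)}$. Enlarge $\Sigma$ so that $\cF$ is lisse outside it.

Let $t\notin\Sigma$. The divisor of $1+tg$ on $\bar U$ is $E_t-\sum a_\nu D_\nu$. So the Kummer sheaf of this function, for any nontrivial character of $\mu_d$, has nontrivial monodromy around every component of the normal crossing divisor $E_t+D$. Its extension by zero to $\bar U$ then equals its total direct image. It follows that $\cF_t$ maps injectively to $H^n(\mathcal U_t)$.

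By Lemma \ref{affine} and Proposition \ref{git}, $\mathcal U_t$ is admissible. As it is smooth, Poincar\'e duality shows that the kernel of $\langle\ ,\ \rangle_\zeta$ on $H^n_c(\mathcal U_t)$ is the kernel of the map to $H^n(\mathcal U_t)$. So $\cF_t$ is subpure of weight $n$ by (P).

By Artin's theorem [BBD, 4.1.2], $R^ih_!\Q_l=0$ for $i<n$, and $Rh_!\Q_l[n+1]$ lies in perverse degrees $\ge0$. Let $\iota$ be the inclusion of the point $0$. The sections of $R^nh_!\Q_l$ supported at $0$ form the group $H^n(\iota^!Rh_!\Q_l)$, which therefore vanishes. So $\cF_0$ injects into $(j_*j^*\cF)_0$, where $j$ is the inclusion of $\A^1-\Sigma$. By Lemma \ref{approx}, it injects into $\cF_s$ for some $s\notin\Sigma$. This proves the first assertion, and Lemma \ref{sub} gives the second.
\end{proof}

In an arbitrary ambient variety, this gives (a) for vanishing cohomology up to an error of one.

\begin{corollary}
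Let $Z$ be smooth and projective of pure dimension $n+1$ over $K$, let $D\subset Z$ be a smooth ample divisor, and put $H=H^n(D)/H^n(Z)$. Then the eigenvalues of Frobenius on $\Gr^W_kH$ have weight $n+k-1$, $n+k$ or $n+k+1$.
\end{corollary}

\begin{proof}
The module $H$ embeds in $H^{n+1}_c(Z-D)$, so it is subpure of weight $n+1$. This gives the upper bound. By hard Lefschetz, the cup product is nondegenerate on the image of $H^n(Z)$ in $H^n(D)$. Hence $H\simeq H^\vee(-n)$, which gives the lower bound.
\end{proof}

\begin{theorem}
Let $K$ be a finite extension of $\Q_p$, and let $X$ be a smooth projective geometrically connected variety of dimension $n$ over $K$.
\begin{enumerate}
\item Assume that there is a surjective morphism $Y\to X_{\bar K}$ from a projective GIT complete intersection $Y$. Then $H^i(X)$ is pure of weight $i$ for all $i$ and all $l\ne p$. For all $k\ge0$ and $\sigma\in W_K$, the trace of $\sigma$ on $P_kH^i(X)$ is a rational number independent of $l$.
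\item Let $f:X\to Z$ be a finite surjective morphism to an arbitrary smooth projective variety over $K$. Assume that $f$ is totally ramified over an ample divisor $D$, in the sense that each geometric point of $D$ has exactly one preimage. Then $H^i(X)/H^i(Z)$ vanishes for $i\ne n$, and $H=H^n(X)/H^n(Z)$ is pure of weight $n$ for all $l\neq p$. For all $k\ge0$ and $\sigma\in W_K$, the trace of $\sigma$ on $P_kH$ is a rational number independent of $l$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (1)]
Let $\psi:Y\to X_{\bar K}$ be the surjection, $m$ the dimension of $Y$, and $\eta$ the first Chern class of an ample line bundle on $Y$. Let $\zeta$ and $\gamma_i$ be the cycles given by Proposition \ref{git}. Write $\psi_*(\eta^{m-n}\cap\zeta)=\kappa[X_{\bar K}]$. Components of $Y$ which dominate $X_{\bar K}$ contribute positively to $\kappa$, and the others contribute zero. So $\kappa>0$, and
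\begin{equation}\label{last}
\langle\psi^*a,\ \eta^{m-n}\cup\psi^*b\rangle_\zeta=\kappa\int_Xa\cup b .
\end{equation}
By Poincar\'e duality on $X$, the map $\psi^*$ is injective and $\psi^*H^i(X)$ meets the kernel of $\langle\ ,\ \rangle_\zeta$ trivially. By (P), $H^i(X)$ is subpure of weight $i$. This holds for every $i$, so $H^i(X)^\vee=H^{2n-i}(X)(n)$ is subpure of weight $-i$. Lemma \ref{sub} shows that $H^i(X)$ is pure of weight $i$.

Now consider the $n$-cycle class
\[
\delta_i=\kappa^{-1}(\psi\times\psi)_*\bigl(\mathrm{pr}_2^*\eta^{m-n}\cap\gamma_i\bigr)
\]
on $(X\times X)_{\bar K}$. By (C) and \eqref{last}, $\int_{\delta_i}a\times b=\int_Xa^{(i)}\cup b$. So $\delta_i$ acts as the projector onto $H^i(X)$ in singular cohomology, and hence for every $l$. This projector commutes with $G_K$. Replacing $\delta_i$ by the average of its finitely many Galois conjugates, we may therefore assume that it is defined over $K$. By Saito's theorem, $\Tr(\sigma\mid H^i(X))$ is rational and independent of $l$ for $\deg\sigma\ge0$. Lemma \ref{trace} finishes the proof.
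\end{proof}

\begin{proof}[Proof of (2)]
The morphism $f$ is finite and flat, and its trace map gives a decomposition $f_*\Q_l=\Q_l\oplus\mathcal G$. Put $H^i=H^i(Z_{\bar K},\mathcal G)\simeq H^i(X)/H^i(Z)$. The sum of the $H^i$ is the orthogonal complement of $f^*H^*(Z)$ in $H^*(X)$. Hence $(H^i)^\vee\simeq H^{2n-i}(n)$.

By assumption $\mathcal G$ vanishes on $D$. So $H^i=H^i_c((Z-D)_{\bar K},\mathcal G)$ is a direct summand of $H^i_c(U)$, where $U=X-f^{-1}(D)$ is smooth and affine. Thus $H^i=0$ for $i<n$, and by duality also for $i>n$. By Proposition \ref{half}, $H^n$ is subpure of weight $n$. By self-duality and Lemma \ref{sub}, it is pure.

The correspondence $1-(\deg f)^{-1}f^*f_*$ is defined over $K$ and projects $H^*(X)$ onto $H^n$. We conclude by Saito's theorem and Lemma \ref{trace}, as before.
\end{proof}

\begin{remark}
(1) The traces on the $P_k$ determine the Frobenius semisimplification of the Weil--Deligne representation [D2, \S8]. So in both cases of the theorem this semisimplification is independent of $l$. The same holds for the Jordan type of $N$, the local $L$-factor, and the Artin and Swan conductors.

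(2) The hypothesis of Theorem 3.3(1) concerns only $X_{\bar K}$. For a variety over a number field which satisfies it over $\bar\Q$, the conclusions hold at every finite place, for all $l$ prime to that place.

(3) Statements (a) and (b) remain unproved for a general smooth projective variety $X$. If $D\subset X$ is a smooth ample divisor, the primitive part of $H^n(X)$ is a quotient of $H^n_c(X-D)$. It would be pure by Proposition \ref{half} if this quotient map had an equivariant section, and we cannot construct one. The proof above also shows that a variety as in Theorem 3.3(1) has algebraic K\"unneth projectors, which is itself not known in general.
\end{remark}

\end{document}
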